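\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Decomposition of Semiprojective Symplectic Varieties]{A Decomposition Theorem for Semiprojective Symplectic Varieties}
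\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Beauville--Bogomolov decomposition for symplectic varieties, possibly singular, that are projective over an affine cone and whose symplectic form has positive weight. After a finite cover, \'etale over the smooth locus, such a variety is the product of the cotangent bundle of an abelian variety, a partial resolution of a conical symplectic singularity, and an integrable system. The proof rests on a form of Matsushita's theorem that does not require compactness. As a consequence, a bionic symplectic variety that is projective over an affine cone is a conical symplectic resolution.
\end{abstract}

\maketitle

\section{Introduction}

Two families of noncompact symplectic varieties dominate geometric representation theory. One consists of conical symplectic resolutions, such as Springer resolutions and quiver varieties; see Braden, Proudfoot and Webster \cite{BPW}. The other consists of integrable systems with a scaling symmetry, such as those of Hitchin \cite{Hi}. Bellamy, Dodd, McGerty and Nevins \cite{BDMN} introduced a class containing both, the symplectic varieties with an \emph{elliptic} $\Gm$-action. They showed that modules over a quantization of such a variety are glued from pieces indexed by its Bia\l ynicki-Birula cells, and they pointed out that the class is strictly larger than that of conical symplectic resolutions.

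It is natural to ask what else the class contains. Without a further condition there is no answer, since the cotangent bundle of every projective manifold is elliptic. But the two basic families share a second property: the map to the affinization is projective. That map is birational in the first family and a Lagrangian fibration in the second. In dimension $2n$ its general fibre could have any dimension from $0$ to $n$, so one might expect many intermediate geometries. We prove that, up to finite covers, the only ones are products.

We define the varieties in Section \ref{intro:def} and state the theorem in Section \ref{intro:main}. Section \ref{intro:mats} presents the splitting of the tangent bundle on which it depends, and Section \ref{intro:apps} gives consequences for the varieties of \cite{BDMN,BDMN2}.

\subsection{Semiprojective Symplectic Varieties}\label{intro:def}
The ground field is $\C$. Following Beauville \cite{Be2}, a \emph{symplectic variety} is a normal variety $X$ with a symplectic form $\omega$ on its smooth locus $X_\reg$ that extends to a regular form on a resolution. Such a variety has canonical singularities and trivial canonical class.

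\begin{defn}\label{def:sp}
A normal variety $X$ with a $\Gm$-action is \emph{semiprojective} if:
\begin{enumerate}
\item the algebra $R=\C[X]$ is finitely generated, $R=\bigoplus_{k\ge0}R_k$, and $R_0=\C$;
\item the affinization map $f:X\to Z=\Spec R$ is projective.
\end{enumerate}
It is a \emph{semiprojective symplectic variety} if, in addition, it is a symplectic variety and $\omega$ has weight $l>0$. We then say that $X$ has \emph{birational type} if $f$ is birational, and \emph{Lagrangian type} if the general fibre of $f$ is Lagrangian.
\end{defn}

The word ``semiprojective'' is used in the spirit of \cite{HS}; the condition is stronger than the one in \cite{HRV}. A smooth semiprojective symplectic variety is elliptic in the sense of \cite{BDMN}, with limits taken at $0$ instead of $\infty$. The smooth varieties of birational type are exactly the conical symplectic resolutions. Moduli spaces of Higgs bundles have Lagrangian type.

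\subsection{The Decomposition Theorem}\label{intro:main}
A \emph{quasi-\'etale cover} of $X$ is a finite surjection from a normal variety that is \'etale over $X_\reg$.

\begin{thm}[Section \ref{sec:proofmain}]\label{thm:main}
Let $X$ be a semiprojective symplectic variety. There are a quasi-\'etale cover $\widetilde X\to X$, to which a power of the $\Gm$-action lifts, and an equivariant isomorphism of symplectic varieties
\[
\widetilde X\;\cong\; T^*A\times X_B\times X_L
\]
with the following properties.
\begin{enumerate}
\item $A$ is an abelian variety, and $\Gm$ scales the fibres of $T^*A$.
\item $X_B$ is a semiprojective symplectic variety of birational type.
\item $X_L$ is a semiprojective symplectic variety of Lagrangian type.
\item The smooth loci of $X_B$ and $X_L$ are simply connected.
\end{enumerate}
If $X$ is smooth, then the cover is \'etale, the action itself lifts, and $X_B$ is a conical symplectic resolution.
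\end{thm}

Any of the factors may be a point. The examples of Section \ref{sec:examples} show that neither the cover nor the projectivity of $f$ can be dropped.

\subsection{An Analogue of Matsushita's Theorem}\label{intro:mats}
Matsushita \cite{Ma} proved that a contraction of a projective irreducible symplectic manifold is constant, birational or Lagrangian. His proof uses the Fujiki relation, which is not available for noncompact varieties. The following statement replaces it. It involves neither compactness nor a group action.

\begin{thm}[Lemma \ref{lem:fibre}, Propositions \ref{prop:trace} and \ref{prop:P}]\label{thm:mats}
Let $X$ be a symplectic variety of dimension $2n$, and let $f:X\to Z$ be a projective surjection with connected fibres onto a normal variety. Suppose that the general fibre $F$ is isotropic, of dimension $g$. Then $F$ is an abelian variety, and there is an orthogonal decomposition of vector bundles
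\[
TX_\reg=T_B\oplus T_L,\qquad \operatorname{rk}T_B=2n-2g,\qquad \operatorname{rk}T_L=2g,
\]
in which $T_B$ is integrable and $TF$ is a Lagrangian subbundle of $T_L|_F$.
\end{thm}

In particular, if $TX_\reg$ has no nontrivial orthogonal decomposition, then $f$ is birational or Lagrangian. The content of the theorem is that the decomposition persists along the degenerate fibres. It comes from averaging $\omega$ over a multisection of $f$. The average is regular, and its eigenvalues with respect to $\omega$ are $0$ and $1$ at a general point, hence at every point.

\subsection{Applications to Elliptic and Bionic Varieties}\label{intro:apps}
The categorical cell decomposition of \cite{BDMN} is sharpest when the fixed set is finite, because its subquotients are then module categories of Weyl algebras. In that case no cover is needed.

\begin{corollary}[Section \ref{sec:cor}]\label{cor:finite}
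Let $X$ be a smooth semiprojective symplectic variety with finitely many fixed points. Then $X$ is the product of a conical symplectic resolution and a smooth variety of Lagrangian type. The cells of $X$ are the products of the cells of the two factors.
\end{corollary}

The Koszul duality of \cite{BDMN2} concerns \emph{bionic} varieties: elliptic symplectic manifolds with a second, commuting $\Gm$-action that is Hamiltonian and has finitely many fixed points.

\begin{corollary}[Section \ref{sec:cor}]\label{cor:bionic}
If a semiprojective symplectic variety carries a $\Gm$-invariant symplectic vector field with an isolated zero, then it has birational type. In particular, a semiprojective bionic variety is a conical symplectic resolution.
\end{corollary}

Thus, among semiprojective varieties, the setting of \cite{BDMN2} coincides with the one in which Braden, Licata, Proudfoot and Webster \cite{BLPW} study category $\cO$. Finally, the two Lagrangian factors in Theorem \ref{thm:main} are distinguished by weights.

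\begin{corollary}[Section \ref{sec:cor}]\label{cor:weights}
The algebra $\C[T^*A]$ is generated by functions of the same weight as the symplectic form. Every nonconstant homogeneous function on $X_L$ has strictly larger weight.
\end{corollary}

These results concern the varieties themselves. We do not prove that every quantization of a product is a product of quantizations, and we do not address the comparison with Fukaya categories proposed in \cite{BDMN}.

\subsection{Relation to Other Work}
The decomposition theorem for compact K\"ahler manifolds with trivial canonical class is due to Bogomolov \cite{Bo} and Beauville \cite{Be1}. For singular projective varieties it was completed by H\"oring and Peternell \cite{HP}, after work of Greb, Kebekus and Peternell \cite{GKP}, Druel \cite{Dr}, and Greb, Guenancia and Kebekus \cite{GGK}. We follow their general plan: split the tangent sheaf, show that the leaves are algebraic, and deduce a product. Their arguments rely on Ricci-flat metrics and on stability of sheaves on projective varieties. Here those tools are replaced by Theorem \ref{thm:mats} and by estimates on weights. We know of no earlier decomposition theorem for the varieties of Definition \ref{def:sp}, even smooth ones.

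Traces of $2$-forms along families of zero-cycles go back to Mumford \cite{Mu}. The splitting of the factor $T^*A$ is modelled on Kawamata's theorem on the Albanese map \cite{Ka}. The compactification of Section \ref{sec:compact} is the one used for Higgs moduli spaces by Hausel \cite{Ha}. For the integrable systems of Seiberg--Witten theory, the inequality in Corollary \ref{cor:weights} is the unitarity bound; see Cecotti \cite{Ce} for a geometric derivation and for its relation to constant abelian subvarieties of the fibres. From birational geometry we use theorems of Ambro \cite{Am}, Braun \cite{Br}, Hacon and McKernan \cite{HM}, and Kebekus \cite{Ke}. Each is stated where it is needed.

\subsection{Outline of the Paper}
Section \ref{sec:geom} collects facts about semiprojective varieties and differential forms. Section \ref{sec:iso} proves Theorem \ref{thm:mats} and shows that, in the semiprojective case, both summands are integrable. Section \ref{sec:pi} splits off the factor $T^*A$. Section \ref{sec:sc} treats varieties with simply connected smooth locus. Section \ref{sec:apps} assembles the proof and gives the applications.

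\subsection{Conventions}
Varieties are irreducible and quasi-projective. Forms and polyvector fields on a normal variety $X$ are by definition those on $X_\reg$. A vector field extends uniquely to a derivation of $\cO_X$, and so has a local flow on all of $X$. A tensor $\tau$ has \emph{weight} $w$ if $s^*\tau=s^w\tau$ for all $s\in\Gm$.

For a $1$-form $\alpha$ we define the vector field $v_\alpha$ by $\iota_{v_\alpha}\omega=\alpha$, and for a function $\phi$ we put $v_\phi=v_{d\phi}$. On a semiprojective symplectic variety, $\xi$ is the vector field generating the action, and $\eta=\frac1l\iota_\xi\omega$, so that $d\eta=\omega$. The vertex of $Z$ is denoted $o$.

\section{The Geometry of Semiprojective Varieties}\label{sec:geom}

A normal $\Gm$-variety is semiprojective as soon as it has an equivariant projective morphism to $\Spec R'$, for some algebra $R'$ as in Definition \ref{def:sp}(1). Indeed, its ring of functions is then a graded domain that is finite over $R'$. So the class is closed under products, equivariant finite covers, and passage to normal closed stable subvarieties.

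\subsection{A Compactification}\label{sec:compact}
Let $X$ be semiprojective, and let $\Gm$ act on $\A^1$ with weight one. The geometric quotient
\[
\overline X=\big((X\times\A^1)\smallsetminus(f^{-1}(o)\times\{0\})\big)/\Gm
\]
is a normal projective variety. It contains $X$ as an open subset, by $x\mapsto[x,1]$, and the complement is $(X\smallsetminus f^{-1}(o))/\Gm$.

\begin{lemma}\label{lem:chow}
Let $X$ be semiprojective.
\begin{enumerate}
\item Every closed $\Gm$-stable analytic subset of $X$ is algebraic. Hence an equivariant holomorphic map between semiprojective varieties is algebraic.
\item A vector field on $X$ that acts locally finitely on $R$ is complete.
\item Suppose that $X_\reg$ is simply connected. Then there is a connected affine algebraic group $G_X$, acting faithfully on $X$ and commuting with $\Gm$, whose Lie algebra contains every invariant vector field.
\end{enumerate}
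\end{lemma}

\begin{proof}
(1) If $S\subset X$ is closed, analytic and stable, then $S\times\A^1$ descends to a closed analytic subset of $\overline X$ that meets $X$ in $S$. Apply Chow's theorem. For a map, apply this to its graph.

(2) The induced vector field on $Z$ is complete, and $f$ is proper.

(3) A resolution of $\overline X$ contains $X_\reg$ as a dense open subset, so it is simply connected. Since $\overline X$ is normal, $\Pic^0(\overline X)=0$. Therefore $\Aut^0(\overline X)$ fixes an ample line bundle and is affine. An invariant vector field on $X$ induces one on $X\times\A^1$, which descends to $\overline X$ and is tangent to the boundary. So we may take for $G_X$ the identity component of the subgroup of $\Aut^0(\overline X)$ that preserves $X$ and commutes with $\Gm$.
\end{proof}

\subsection{Pulling Back Differential Forms}
A normal variety $Y$ has \emph{klt type} if $(Y,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$. Smooth varieties and symplectic varieties have klt type.

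\begin{thm}[Kebekus \cite{Ke}]\label{thm:keb}
For every morphism $Y'\to Y$ of varieties of klt type there is a pullback map from forms on $Y$ to forms on $Y'$. These maps are compatible with composition, and they agree with the usual pullback wherever the latter is defined.
\end{thm}

The image of the morphism is allowed to lie in the singular locus of $Y$.

\begin{lemma}\label{lem:vanish}
Let an algebraic group act on a variety $X$ of klt type, and let $u$ be a vector field from its Lie algebra that vanishes at $x\in X$. If $P$ is an endomorphism of $TX_\reg$, then $Pu$ vanishes at $x$.
\end{lemma}

\begin{proof}
Let $\phi$ be a function near $x$, and put $\alpha=d\phi\circ P$. We must show that the regular function $\alpha(u)$ vanishes at $x$. Take an equivariant resolution $X'\to X$. Then $u$ lifts to a vector field $u'$, and $\alpha$ pulls back to a regular form $\alpha'$. Let $E$ be a component of the smooth locus of the reduced fibre over $x$. The flow of $u$ fixes $x$, so $u'$ is tangent to $E$. The map $E\to X$ factors through a point, so $\alpha'|_E=0$ by Theorem \ref{thm:keb}. Hence $\alpha'(u')$, which is the pullback of $\alpha(u)$, vanishes on $E$.
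\end{proof}

\section{Isotropic Fibrations}\label{sec:iso}

In Sections \ref{sec:fibre} and \ref{sec:average}, $f:X\to Z$ is any morphism as in Theorem \ref{thm:mats}.

\subsection{The General Fibre}\label{sec:fibre}
Let $Z^\circ$ be the largest open subset of $Z_\reg$ over which $f$ is smooth. Where $f$ is a submersion of smooth varieties, put $V=\ker df$. By hypothesis $V\subset V^\perp$. Along a fibre $F=f^{-1}(z)$, the map $\alpha\mapsto v_{f^*\alpha}$ gives a trivialization
\begin{equation}\label{eq:triv}
T_z^*Z\otimes\cO_F\cong V^\perp|_F .
\end{equation}

\begin{lemma}\label{lem:fibre}
The set $Z^\circ$ is nonempty, and the fibres over it are abelian varieties.
\end{lemma}

\begin{proof}
Let $F$ be a general fibre, or any fibre over $Z^\circ$. It is normal, and $F'=F\cap X_\reg$ is smooth with complement of codimension at least two. By adjunction $\det TF'$ is trivial. Since $\omega^n$ extends to a resolution of $X$, a resolution of $F$ has a nonzero canonical form. So $F$ is not uniruled.

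By \eqref{eq:triv}, $TF'$ is a subbundle of a trivial bundle. The coordinates of a generator of $\det TF'$ are regular functions on $F'$, hence constant. Thus $TF'$ is a constant subbundle, and it is spanned by global vector fields. It follows that $\Aut^0(F)$ has an open orbit. As $F$ is not uniruled, $\Aut^0(F)$ is an abelian variety. So the orbit is also closed, and $F$ is an abelian variety. In particular the general fibre is smooth, and $Z^\circ\neq\emptyset$ by generic flatness.
\end{proof}

\subsection{Averaging the Symplectic Form}\label{sec:average}

\begin{defn}
A closed $2$-form $\sigma$ on $X$ is \emph{admissible} if, over $Z^\circ$, it is the pullback of a $2$-form $\sigma_Z$ on $Z$ and agrees with $\omega$ on $V^\perp\times V^\perp$.
\end{defn}

By our conventions, $\sigma$ is regular on all of $X_\reg$, and $\sigma_Z$ on all of $Z_\reg$.

\begin{prop}\label{prop:trace}
An admissible form exists.
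\end{prop}

\begin{proof}
Let $X'\to X$ be a resolution. Choose a closed subvariety of $X'$ that is generically finite and surjective over $Z$, of degree $d$ say. Let $M$ be a resolution of it, and $\omega_M$ the pullback of $\omega$. Define $\sigma_Z$ to be $1/d$ times the trace of $\omega_M$ under $M\to Z$.

The trace of a regular form under a proper, generically finite map of smooth varieties is regular. So $\sigma_Z$ is regular on $Z_\reg$. Let $\Gamma$ be a resolution of the union of the components of $X'\times_ZM$ that dominate $X'$. Then $\sigma=f^*\sigma_Z$ is $1/d$ times the trace, under $\Gamma\to X'$, of the pullback of $\omega_M$. So $\sigma$ is regular on $X'$.

Near a general point $z$ we have $\sigma_Z=\frac1d\sum_{i=1}^d s_i^*\omega$, where the $s_i$ are holomorphic local sections of $f$. Thus $\sigma$ is closed. For $\alpha,\beta\in T_z^*Z$, write $v_\alpha,v_\beta$ for the corresponding sections of $V^\perp|_F$. The function $\omega(v_\beta,v_\alpha)=\beta(df(v_\alpha))$ is constant on $F$. Hence $df(v_\alpha)$ is a single vector $\bar v_\alpha\in T_zZ$. The vector $ds_i(\bar v_\alpha)$ differs from $v_\alpha(s_i(z))$ by an element of $V$, and $V$ lies in the radical of $\omega|_{V^\perp}$. Therefore
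\[
(s_i^*\omega)(\bar v_\alpha,\bar v_\beta)=\omega(v_\alpha,v_\beta)
\]
for every $i$. So $\sigma=\omega$ on $V^\perp$ along a general fibre, and by continuity over $Z^\circ$.
\end{proof}

\begin{prop}\label{prop:P}
Let $\sigma$ be admissible, and define an endomorphism $P$ of $TX_\reg$ by $\sigma(u,w)=\omega(Pu,w)$.
\begin{enumerate}
\item We have $P^3=P^2$. The bundles $T_B=\im P^2$ and $T_L=\ker P^2$ are orthogonal complements, of ranks $2n-2g$ and $2g$, and $T_B$ is integrable.
\item Over $Z^\circ$ we have $V\subset T_L$, $\;V^\perp=V\oplus T_B$, and $\im(P^2-P)\subset V$.
\end{enumerate}
\end{prop}

\begin{proof}
As $\sigma$ is skew, $P$ is self-adjoint for $\omega$. Work first over $Z^\circ$. Since $\sigma$ is a pullback, $PV=0$, and so $\im P\subset V^\perp$. Since $\sigma=\omega$ on $V^\perp$, we have $(P-1)V^\perp\subset V$. Thus $P$ acts by $0$, $1$ and $0$ on $V$, $V^\perp/V$ and $TX/V^\perp$ respectively. It follows that $(P-1)P$ has image in $V$, that $P(P-1)P=0$, and that $P$ has characteristic polynomial $t^{2g}(t-1)^{2n-2g}$.

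The last two statements extend to $X_\reg$ by continuity. So $P^2$ is a self-adjoint idempotent of rank $2n-2g$. Its image equals $\ker(P-1)$, which is the kernel of the closed form $\omega-\sigma$ and is therefore integrable. Finally, $T_B\subset V^\perp$ and $V\subset T_L$, so $V^\perp=V\oplus T_B$ by a count of ranks.
\end{proof}

This proves Theorem \ref{thm:mats}.

\subsection{Weights of Vertical Fields}
From now on $X$ is a semiprojective symplectic variety, and $f$ is its affinization. The form $\eta$ extends to an equivariant resolution $X'$. Its restriction to a general fibre of $X'\to Z$ is closed, because that fibre is smooth and projective. So the general fibre of $f$ is isotropic, and the results above apply.

Call a $k$-vector field on $X$ \emph{vertical} if it lies in $\bigwedge^kV$ over $Z^\circ$.

\begin{lemma}\label{lem:weight}
\mbox{}
\begin{enumerate}
\item Let $\lambda$ be any action of $\Gm$ on $X$ whose weights on $R$ are nonnegative. A vertical polyvector field of negative $\lambda$-weight is zero.
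\item If $X_\reg$ is simply connected, then a vertical vector field that is invariant under the given $\Gm$-action is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\nu$ be a vertical $k$-vector field of weight $w$. Let $\theta$ be the Fubini--Study form of a projective embedding of $X$. Pairing $\nu$ with differentials of affine coordinates gives regular functions, by normality. So the pointwise norm $|\nu|_\theta$ is locally bounded on $X$, including near singular points.

For $z\in Z^\circ$, let $\rho(z)$ be the average of $|\nu|_\theta^2$ over $F=f^{-1}(z)$ for the Haar probability measure. Up to a universal constant, $|\nu|^2_\theta$ is $\theta^k(\nu,\bar\nu)$, and $\nu|_F$ is translation invariant. So $\rho(z)$ is obtained by evaluating on $(\nu,\bar\nu)$ the translation-invariant representative of the class $[\theta^k|_F]$. The connected group $\Gm$ preserves the class $[\theta]$. Hence
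\[
\rho(\lambda(s)z)=|s|^{2w}\rho(z).
\]
As $s\to0$, the point $\lambda(s)z$ converges in $Z$. Since $f$ is proper, the left side stays bounded. If $w<0$, this forces $\rho(z)=0$.

(2) Such a field kills $R$. So it belongs to the Lie algebra of the subgroup of $G_X$ that acts trivially on $Z$. The identity component of this subgroup is affine and acts on each fibre over $Z^\circ$. A connected affine group acts trivially on an abelian variety.
\end{proof}

\begin{prop}\label{prop:split}
There are closed $2$-forms $\omega_B$ and $\omega_L$ of weight $l$, with $\omega=\omega_B+\omega_L$, such that $\omega_B$ is admissible and its endomorphism $P$ is idempotent. In particular,
\[
T_L=\ker\omega_B,\qquad T_B=\ker\omega_L,
\]
and both subbundles are integrable and $\Gm$-stable.
\end{prop}

\begin{proof}
The subbundle $V^\perp$ is $\Gm$-stable and $\omega$ has weight $l$. So the weight $l$ component of an admissible form is admissible. Call it $\omega_B$. The corresponding $P$ has weight zero. The skew map $(P^2-P)\circ\omega^{-1}$ from $T^*X_\reg$ to $TX_\reg$ is a bivector field of weight $-l$. It is vertical by Proposition \ref{prop:P}(2), so it vanishes by Lemma \ref{lem:weight}(1).
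\end{proof}

We fix these forms, and write $\sigma_Z$ for the form on $Z$ that pulls back to $\omega_B$. By the Frobenius theorem, every point of $X_\reg$ has a neighbourhood $U_B\times U_L$, a product of polydiscs whose factors are tangent to $T_B$ and $T_L$. We call such a neighbourhood a \emph{box}.

\section{The Fundamental Group and the Abelian Factor}\label{sec:pi}

\subsection{The Fundamental Group}

\begin{prop}\label{prop:pi}
The variety $Z$ has klt type. If $F$ is a fibre over $Z^\circ$, the image of $\pi_1(F)$ has finite index in $\pi_1(X_\reg)$.
\end{prop}

\begin{proof}
For a prime divisor $D\subset Z$, let $m_D$ be the least multiplicity in $f^*D$ of a component dominating $D$. Put $\Delta'=\sum_D(1-1/m_D)D$. This divisor is $\Gm$-stable and supported outside $Z^\circ$.

We use the canonical bundle formula \cite[Theorems 0.2 and 3.1]{Am}, in the relative form of \cite[Section 2]{Am}. Since $X$ is klt and $K_X\sim0$, it gives a projective resolution $\mu:Z'\to Z$ and $\Q$-divisors $B'$ and $M'$ on $Z'$ such that:
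\begin{itemize}
\item $K_{Z'}+B'+M'\sim_\Q0$;
\item $(Z',B')$ is sub-klt, and $M'$ is nef over $Z$;
\item the coefficient of $D$ in $\mu_*B'$ is $1-c_D$, where $c_D$ is the log canonical threshold of $f^*D$ over the generic point of $D$.
\end{itemize}
As $c_D\le1/m_D$, we have $\mu_*B'\ge\Delta'$. The divisor $M'$ is big over $Z$ because $\mu$ is birational, and $Z$ is affine. By Kodaira's lemma and Bertini's theorem, $M'\sim_\Q M''$ for an effective $M''$ such that $(Z',B'+M'')$ is sub-klt. Then $\Delta=\mu_*(B'+M'')$ satisfies $\Delta\geq\Delta'$, and $(Z,\Delta)$ is klt.

The group $\pi_1(f^{-1}(Z^\circ))$ surjects onto $\pi_1(X_\reg)$. So the image of $\pi_1(F)$ is normal, and the quotient $Q$ is a quotient of $\pi_1(Z^\circ)$. A small loop around a component of $f^*D$ of multiplicity $m_D$ is trivial in $\pi_1(X_\reg)$, and it maps to the $m_D$-th power of a loop around $D$. Hence $Q$ is a quotient of the orbifold fundamental group of $(Z_\reg,\Delta')$. By the contracting action, this group is unchanged when $Z$ is replaced by a small neighbourhood of $o$. Braun's theorem \cite[Theorem 1]{Br} asserts that this local group is finite whenever $(Z,\Delta)$ is klt for some $\Delta\ge\Delta'$.
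\end{proof}

\subsection{Splitting Off a Cotangent Bundle}

\begin{prop}\label{prop:alb}
Suppose that $\pi_1(X_\reg)$ is abelian. Then $X$ has an equivariant finite \'etale cover isomorphic to $T^*A\times X_2$, where $A$ is an abelian variety and $X_2$ is a semiprojective symplectic variety whose smooth locus has finite fundamental group.
\end{prop}

\begin{proof}
\emph{Step 1: the Albanese map.} Let $X'\to X$ be an equivariant projective resolution that is an isomorphism over $X_\reg$. Let $A_0$ be the Albanese variety of a smooth projective compactification $\widehat X$ of $X'$. By \cite{BB}, a dense open subset of $X'$ is a Zariski locally trivial bundle of affine spaces over a smooth projective variety $Y$. Thus
\[
b_1(\widehat X)\le b_1(X')\le b_1(Y)=b_1(\widehat X).
\]
The exceptional divisors of $X'\to X$ have independent classes in $H^2(X',\Q)$, by the negativity lemma. So $b_1(X_\reg)=b_1(X')$, and $H^1(A_0,\Q)\cong H^1(X_\reg,\Q)$. If $A_0$ is a point there is nothing to prove, so assume it is not.

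The Albanese map descends to a morphism $a:X\to A_0$, since $X$ has rational singularities. It is $\Gm$-invariant, since $A_0$ contains no rational curves. We represent classes in $H^1(A_0,\C)$ by translation-invariant forms, and pull them back to $X'$ without change of notation. By Proposition \ref{prop:pi}, $H^1(A_0,\C)\to H^1(F,\C)$ is injective.

\emph{Step 2: Hamiltonians.} Let $\theta$ be a K\"ahler form on $X'$ with integral class. For $c\in H^1(A_0,\C)$ and $z\in Z^\circ$, put
\[
t_c(z)=\int_{f^{-1}(z)}\eta\wedge c\wedge\theta^{g-1}.
\]
Let $w$ be a complex tangent vector at $z$, and let $\tilde w$ be a smooth lift of $w$ along $F=f^{-1}(z)$. Since $d\eta=\omega$ and $\omega|_F=0$,
\begin{equation}\label{eq:dt}
dt_c(w)=\int_F\iota_{\tilde w}\omega\wedge c\wedge\theta^{g-1}.
\end{equation}
This vanishes when $w$ has type $(0,1)$, so $t_c$ is holomorphic. The fibres have constant volume, so $t_c$ is locally bounded on $Z$. It therefore extends to $Z$. It has weight $l$, so $t_c\in R_l$ by Lemma \ref{lem:chow}(1).

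Let $u_c$ be the vector field defined by $\omega(\,\cdot\,,u_c)=dt_c$. We claim that $u_c$ is vertical, and that
\begin{equation}\label{eq:uc}
\gamma(u_c)=\int_F\gamma\wedge c\wedge\theta^{g-1}\qquad\text{for all }\gamma\in H^0(F,\Omega^1_F).
\end{equation}
Indeed, the right side defines a translation-invariant vector field $u$ on $F$. For $w$ of type $(1,0)$, the form $\iota_{\tilde w}\omega|_F$ does not depend on the lift, because $F$ is isotropic. Using local holomorphic lifts, we see that it is holomorphic. So \eqref{eq:dt} reads $dt_c(w)=\omega(\tilde w,u)$, whence $u=u_c|_F$.

\emph{Step 3: an action of an abelian variety.} By \eqref{eq:uc}, the fields $u_c$ commute, and $u_c=0$ when $c$ has type $(1,0)$. They are complete by Lemma \ref{lem:chow}(2). If $c$ is integral, \eqref{eq:uc} says that $u_c|_F$ lies in the period lattice of $F$, so its time-one flow is the identity. Hence the dual abelian variety
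\[
A=H^1(A_0,\C)\big/\big(H^{1,0}(A_0)+H^1(A_0,\Z)\big)
\]
acts on $X$, preserving $\omega$ and commuting with $\Gm$. Write $\fa=\Lie A$.

For $\alpha\in H^{1,0}(A_0)$, the function $\alpha(u_c)$ is constant by \eqref{eq:uc}. The resulting pairing between $H^{1,0}(A_0)$ and $\fa$ is perfect, by Step 1 and the Hodge--Riemann relations on $F$. So $a$ is equivariant with respect to an isogeny $A\to A_0$. Let $X_1$ be a connected component of $X\times_{A_0}A$. The diagonal action of $A$ preserves it, and the projection $a_1:X_1\to A$ is equivariant for the action of $A$ on itself.

\emph{Step 4: the product.} The functions $t_c$ define a map $t:X_1\to\fa^*$. For an invariant $1$-form $\alpha\in\fa^*$ on $A$, write $v_\alpha$ for the symplectic vector field associated with $a_1^*\alpha$. It has weight $-l$, so it is complete by Lemma \ref{lem:chow}(2). We have $dt_c(v_\alpha)=\alpha(u_c)$, a constant. Also $\omega(v_\alpha,v_{\alpha'})=0$, since this is a regular function of negative weight. Symplectic vector fields with constant mutual pairings commute.

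So $A\times\fa^*$ acts symplectically on $X_1$, and $(a_1,t):X_1\to A\times\fa^*$ is equivariant for the translation action on the target. Therefore
\[
X_1\cong(A\times\fa^*)\times X_2,\qquad X_2=(a_1,t)^{-1}(0,0).
\]
The two factors are orthogonal, and $\omega$ restricts on the first to the canonical form of $T^*A$, up to the choice of sign of $t$. The isomorphism is $\Gm$-equivariant, hence algebraic, and $X_2$ is a semiprojective symplectic variety. Finally, $\pi_1((X_1)_\reg)$ is a finitely generated abelian group of rank $2\dim A$. So $\pi_1((X_2)_\reg)$ is finite.
\end{proof}

\section{The Simply Connected Case}\label{sec:sc}

\begin{thm}\label{thm:sc}
Let $X$ be a semiprojective symplectic variety whose smooth locus is simply connected. Then there is an equivariant isomorphism of symplectic varieties $X\cong X_B\times X_L$, where $X_B$ has birational type and $X_L$ has Lagrangian type.
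\end{thm}

The proof occupies this section. We may assume that $0<g<n$.

\subsection{Splitting the $\Gm$-Action}
Write $\xi=\xi_B+\xi_L$ according to the decomposition of Proposition \ref{prop:split}. Both summands are $\Gm$-invariant. Since $\omega_B$ and $\omega_L$ are closed, Cartan's formula gives
\begin{equation}\label{eq:lie}
\mathcal L_{\xi_L}\omega_B=0,\qquad \mathcal L_{\xi_L}\omega_L=l\,\omega_L .
\end{equation}

\begin{lemma}\label{lem:lambda}
There are an integer $N>0$ and an action $\lambda$ of $\Gm$ on $X$, commuting with the given action, for which $\omega_B$ has weight $0$, $\omega_L$ has weight $Nl$, and the weights on $R_k$ lie in $[0,Nk]$.
\end{lemma}

\begin{proof}
Let $G$ be the smallest algebraic subgroup of $G_X$ whose Lie algebra contains $\xi_L$. It is connected, commutative and affine, so it is the product of a torus $T$ and a unipotent group. Let $\zeta\in\Lie T$ be the semisimple part of $\xi_L$. By \eqref{eq:lie}, $T$ fixes $\omega_B$ and scales $\omega_L$ by a character $\chi$ with $\langle\chi,\zeta\rangle=l$.

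Define the \emph{slope} of a $T$-eigenvector in $R_k$, for $k>0$, to be its character divided by $k$. As $R$ is finitely generated, the convex hull of the slopes is a rational polytope $\Pi$. We claim that
\begin{equation}\label{eq:vertex}
\langle\nu,\zeta\rangle\in\{0,1\}\quad\text{for every vertex $\nu$ of $\Pi$.}
\end{equation}

The eigenvectors of slope different from $\nu$ span a $G$-stable prime ideal of $R$. Let $Z_\nu\neq\{o\}$ be its zero set. Then $f^{-1}(Z_\nu\smallsetminus\{o\})/\Gm$ is a nonempty closed $G$-stable subset of $\overline X$. By Borel's fixed point theorem, there is a point $x\in f^{-1}(Z_\nu\smallsetminus\{o\})$ whose $\Gm$-orbit is $G$-stable. The group $G$ acts on this orbit through a character, so $\xi_L(x)=\zeta(x)=c\,\xi(x)$ for some $c\in\C$. Some eigenvector of slope $\nu$ is nonzero at $x$. Applying $\zeta$ and $\xi$ to it gives $c=\langle\nu,\zeta\rangle$ and $\xi(x)\ne0$.

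The field $\xi_L-c\,\xi$ vanishes at $x$. By Lemma \ref{lem:vanish}, so does $P(\xi_L-c\,\xi)=-c\,\xi_B$. But $\xi_B(x)=(1-c)\xi(x)$. Hence $c(1-c)=0$, which proves \eqref{eq:vertex}.

The values of $\zeta$ on $\chi$ and on the vertices of $\Pi$ are thus rational. A system of linear equations over $\Q$ that has a complex solution has a rational one. So some rational cocharacter of $T$ takes the same values. Let $\lambda$ be $N$ times this cocharacter, with $N$ chosen to clear denominators.
\end{proof}

Let $R_B\subset R$ be the ring of $\lambda$-invariants, put $Z_B=\Spec R_B$, and let $h:X\to Z_B$ be the natural map. The variety $Z_B$ is normal. Since the weights of $\lambda$ are nonnegative, we may also regard $Z_B$ as the fixed locus of $\lambda$ in $Z$. Then
\begin{equation}\label{eq:limit}
h(x)=\lim_{s\to0}f(\lambda(s)x).
\end{equation}
The fibres of $Z\to Z_B$ are cones, so the fibres of $h$ are connected.

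\begin{lemma}\label{lem:h}
We have $T_L\subset\ker dh$, with equality on a dense open subset. The action $\lambda$ is generated by $N\xi_L$.
\end{lemma}

\begin{proof}
Let $\phi\in R_B$, and let $w$ be the $T_L$-component of $v_\phi$. Over $Z^\circ$ the field $v_\phi$ lies in $V^\perp=V\oplus T_B$, so $w$ is vertical. It is determined by the equation $\iota_w\omega_L=d\phi$ on $T_L$, so its $\lambda$-weight is $-Nl$. By Lemma \ref{lem:weight}(1), $w=0$. Thus $T_L\subset\ker dh$.

The action $\lambda$ on $Z$ extends to a morphism $m:\A^1\times Z\to Z$. Since $Z$ has klt type, Theorem \ref{thm:keb} gives a regular form $m^*\sigma_Z$ on $\A^1\times Z_\reg$. For $s\neq0$ its restriction to $\{s\}\times Z_\reg$ is $\sigma_Z$, because $\sigma_Z$ is $\lambda$-invariant. By continuity the same holds for $s=0$. But $m(0,\cdot)$ factors through $Z_B$. By compatibility with composition, $\sigma_Z$ is generically the pullback of a form on the smooth locus of $Z_B$. Hence $\ker dh\subset\ker\omega_B=T_L$ at a general point.

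The generator $\xi_\lambda$ of $\lambda$ kills $R_B$, so it lies in $T_L$. The field $\delta=\xi_\lambda-N\xi_L$ commutes with $\xi$, and it preserves $\omega$ by \eqref{eq:lie}. So it preserves $\eta$, and $\iota_\delta\omega=-d(\eta(\delta))$ with $\eta(\delta)\in R$. Hence, over $Z^\circ$, the field $\delta$ lies in $V^\perp\cap T_L=V$. By Lemma \ref{lem:weight}(2), $\delta=0$.
\end{proof}

We now replace the given action by its $N$-th power. This does no harm: the original action preserves $T_B$ and $T_L$, so it will act on each factor of the product that we construct. After this change, $\xi_L$ generates $\lambda$, and $\xi_B$ also generates an action of $\Gm$.

\subsection{The Lagrangian Factor}
For $\phi\in R_B$, the field $v_\phi$ lies in $T_B$ and is $\lambda$-invariant. So $R_B$ is a Poisson subalgebra of $R$. By Lemma \ref{lem:h}, its bracket is generically nondegenerate. Let $Z_B^\circ$ be the open subset of the smooth locus of $Z_B$ on which it is nondegenerate, and put $W_1=h^{-1}(Z_B^\circ)$. Fix a fibre $X_L$ of $h$ over $Z_B^\circ$, with the action $\lambda$.

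\begin{lemma}\label{lem:psi}
The fibre $X_L$ is a normal semiprojective variety. There is an equivariant morphism $\psi:W_1\cup X_\reg\to X_L$ such that:
\begin{enumerate}
\item $(h,\psi):W_1\to Z_B^\circ\times X_L$ is an isomorphism;
\item on every box $U_B\times U_L$, the map $\psi$ is the projection to $U_L$ followed by a local biholomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a flat connection.} The Hamiltonian fields of elements of $R_B$ span the tangent bundle of $Z_B^\circ$. So every local vector field on $Z_B^\circ$ lifts to a vector field on its preimage that takes values in $T_B$. The lift is unique, by Lemma \ref{lem:h}, and hence $\lambda$-invariant. Lifting preserves brackets because $T_B$ is integrable.

Take $z\in Z_B^\circ\subset Z$, and lift the coordinate vector fields near $z$. The set $f^{-1}(z)$ is compact. So it has a neighbourhood on which the joint flow of the lifts is defined for all times in a fixed polydisc. By invariance, the same holds on every $\lambda$-translate of this neighbourhood. By \eqref{eq:limit} and the properness of $f$, these translates cover the preimage under $h$ of a neighbourhood of $z$. Therefore $W_1\to Z_B^\circ$ is a flat holomorphic fibre bundle. Its fibre $X_L$ is connected and normal. It is projective over a fibre of $Z\to Z_B$, so it is semiprojective.

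\emph{Step 2: the monodromy is trivial.} Since $X_\reg$ is simply connected, $\pi_1((W_1)_\reg)$ is normally generated by small loops around the divisorial components of $X_\reg\smallsetminus W_1$. This group surjects onto $\pi_1(Z_B^\circ)$. So it suffices to show that these loops have trivial monodromy.

On a box, $h$ depends only on the first coordinate. So the box meets $W_1$ in $U_B^\circ\times U_L$, where $U_B^\circ\subset U_B$ is the complement of a proper analytic subset. A small loop can be chosen of the form $\gamma\times\{y\}$, with $\gamma$ a loop in $U_B^\circ$. As $y$ varies, these are closed horizontal lifts of one and the same loop in $Z_B^\circ$. The monodromy of that loop therefore fixes the open subset $\{\gamma(0)\}\times U_L$ of the fibre pointwise. The fibre is irreducible, so the monodromy is the identity.

\emph{Step 3: extension and algebraicity.} Parallel transport now defines a holomorphic map $\psi:W_1\to X_L$ satisfying (1). On $U_B^\circ\times U_L$ it is independent of the first coordinate, since $U_B^\circ$ is connected. So it extends over every box, and (2) holds. It commutes with $\lambda$ and is constant along $\xi_B$, so it is $\Gm$-equivariant.

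Embed $X_L$ equivariantly as a locally closed subvariety of a projective space $\PP$. By Levi's extension theorem, $\psi$ is a meromorphic map from the normal variety $X$ to $\PP$. The closure of its graph is a stable analytic subset of $X\times\PP$, and is algebraic by Lemma \ref{lem:chow}(1). So $\psi$ is a morphism.
\end{proof}

Let $f_L:X_L\to Z_L=\Spec R_L$ be the affinization of $X_L$. Since $X$ is normal, $\psi$ embeds $R_L$ in $R$.

\begin{lemma}\label{lem:tensor}
We have $R=R_B\otimes R_L$. Thus $Z=Z_B\times Z_L$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:psi}(1),
\[
R_B\otimes R_L\subset R\subset\C[Z_B^\circ]\otimes R_L .
\]
Write $\phi\in R$ as $\sum_{j=1}^r a_j\otimes b_j$, with the $b_j$ linearly independent. On a box, the $b_j$ are linearly independent functions on $U_L$, by Lemma \ref{lem:psi}(2). Choose $y_1,\dots,y_r\in U_L$ such that the matrix $(b_j(y_i))$ is invertible. Then each $a_j$ is a linear combination of the functions $\phi(\,\cdot\,,y_i)$, which are holomorphic on $U_B$. So $a_j$ is regular on $X_\reg$, and hence on $X$. It is $\lambda$-invariant, so it lies in $R_B$.
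\end{proof}

It follows that the general fibre of $f_L$ is a general fibre of $f$, and so is an abelian variety of dimension $g=\frac12\dim X_L$. Choose a smooth dense open subset $Z_L^\circ\subset Z_L$ over which $f_L$ is smooth with abelian fibres. Put
\[
X_L^\circ=f_L^{-1}(Z_L^\circ),\qquad W_2=f^{-1}(Z_B\times Z_L^\circ).
\]

\subsection{The Birational Factor}

\begin{lemma}\label{lem:XB}
There is a normal variety $X_B$, projective over $Z_B$ and isomorphic to it over $Z_B^\circ$, such that $(h,\psi)$ induces an isomorphism $W_2\cong X_B\times X_L^\circ$.
\end{lemma}

\begin{proof}
The closure of the graph of $\psi$ in $X\times_{Z_L}X_L$ is proper and birational over $X$. By Hacon and McKernan \cite[Corollary 1.5]{HM}, the fibres of a proper birational morphism to a klt variety are rationally chain connected. Over $W_2$, our fibres lie in abelian varieties, so they are points. By Zariski's main theorem, $\psi$ extends to a morphism $W_2\to X_L^\circ$.

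By Lemma \ref{lem:psi}(2), every local vector field on $X_L^\circ$ lifts uniquely to a section of $T_L$. By normality the lift extends over the singular points of $W_2$. Lifting preserves brackets, and $h$ is constant along the lifts. The map $(h,\psi):W_2\to Z_B\times X_L^\circ$ is proper, because $f$ is. So every path in $X_L^\circ$ lifts, and $\psi:W_2\to X_L^\circ$ is a flat holomorphic fibre bundle whose parallel transport preserves $h$.

Let $X_B$ be a fibre of this bundle. It is normal, and it is projective over $Z_B$. The dense open set $W_1\cap W_2$ is preserved by parallel transport, so it meets $X_B$ in a dense subset. By Lemma \ref{lem:psi}(1), that subset is isomorphic to $Z_B^\circ$ via $h$. The monodromy preserves $h$, so it is trivial. Thus $W_2\cong X_B\times X_L^\circ$. This isomorphism agrees with $(h,\psi)$ on a dense open set, so it is algebraic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sc}}
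Lemmas \ref{lem:psi} and \ref{lem:XB} identify the open subset $W=W_1\cup W_2$ of $X$ with
\[
(Z_B^\circ\times X_L)\cup(X_B\times X_L^\circ)\subset X_B\times X_L .
\]
The complement of $W$ in $X_B\times X_L$ has codimension at least two. So does its complement in $X$, because in each box it is the product of a proper analytic subset of $U_B$ with a proper analytic subset of $U_L$. In particular, the smooth loci of $X_B$ and $X_L$ are simply connected.

A smooth projective compactification of $(X_B)_\reg$ therefore has $H^1(\cO)=0$. It follows from \cite[Exercise III.12.6]{Har} that every Weil divisor class on $X_B\times X_L$ is a sum of classes from the two factors. Let $\cM$ be an ample line bundle on $X$. Then $\cM|_W$ extends to a sheaf $\cM_B\boxtimes\cM_L$ on the product, with $\cM_B$ and $\cM_L$ reflexive of rank one. For $z\in Z_B^\circ$ and $y\in X_L^\circ$, the slices $X_B\times\{y\}$ and $\{z\}\times X_L$ lie in $W$. Restricting to them shows that $\cM_B$ and $\cM_L$ are ample line bundles. Both $X$ and $X_B\times X_L$ are normal and projective over $Z$, so
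\[
X=\Proj\bigoplus_{m\ge0}H^0(W,\cM^{\otimes m})=X_B\times X_L .
\]

The factors are tangent to $T_B$ and $T_L$. The forms $\omega_B$ and $\omega_L$ are closed, with kernels $T_L$ and $T_B$. So they are pulled back from symplectic forms on $X_B$ and $X_L$. These extend to resolutions because $\omega$ does. The $\Gm$-action preserves the two foliations, so it acts on each factor, and both factors are semiprojective. By construction, $X_B$ has birational type and $X_L$ has Lagrangian type. \qed

\section{The Decomposition Theorem and Applications}\label{sec:apps}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}
A subgroup of finite index in $\pi_1(X_\reg)$ determines a quasi-\'etale cover of $X$. This cover is a symplectic variety. A power of the $\Gm$-action lifts to it and makes it semiprojective. If $X$ is smooth, then the cover is \'etale. In that case the action itself lifts, because $X$ has a fixed point and so the orbits of the circle are contractible loops.

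By Proposition \ref{prop:pi}, we may pass to such a cover and assume that $\pi_1(X_\reg)$ is abelian. Proposition \ref{prop:alb} gives a further cover $T^*A\times X_2$. Replace $X_2$ by the quasi-\'etale cover whose smooth locus is simply connected, and apply Theorem \ref{thm:sc} to it. If $X$ is smooth, then so are all the factors. \qed

\subsection{Proofs of the Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The open Bia\l ynicki-Birula cell of $X$ is an affine space, so $X$ is simply connected. Apply Theorem \ref{thm:sc}. Fixed points and attracting sets in a product are products of those in the factors.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weights}]
The first assertion is clear. Let $l$ be the weight of the symplectic form, and let $\phi$ be a function of weight $k$ on $X_L$. On $X_L$ we have $V^\perp=V$, so $v_\phi$ is a vertical vector field of weight $k-l$. If $k\le l$, it vanishes by Lemma \ref{lem:weight}, and $\phi$ is constant.
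\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bionic}]
An invariant symplectic vector field $u$ preserves $\eta$. So $u=v_\phi$, where $\phi=-\eta(u)$ has the same weight as $\omega$. Pull $\phi$ back to the cover of Theorem \ref{thm:main}. The cover is finite and commutes with the flows, so $v_\phi$ still has an isolated zero.

By Corollary \ref{cor:weights}, $\phi$ is the sum of a fibrewise linear function on $T^*A$ and a function on $X_B$. The first summand generates a translation of $A$. It must vanish, since $v_\phi$ has a zero. So the zero set of $v_\phi$ is a union of copies of $T^*A\times X_L$. This variety is therefore a point, and $g=0$.

If $X$ is bionic, the Hamiltonian action preserves the projective set $f^{-1}(o)$, so it has a fixed point. That point is an isolated zero of the generating vector field.
\end{proof}

\subsection{Examples}\label{sec:examples}

\begin{example}
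The cover is needed even for smooth varieties. Let $E$ be an elliptic curve. Then $\operatorname{Sym}^2E=(E\times\PP^1)/E[2]$, so
\[
X=T^*\operatorname{Sym}^2E=(T^*E\times T^*\PP^1)/E[2]
\]
is semiprojective, with $n=2$ and $g=1$. It is not an equivariant product of surfaces, because its fixed locus $\operatorname{Sym}^2E$ is not a product of curves.
\end{example}

\begin{example}
The Lagrangian factor in Corollary \ref{cor:finite} can be nontrivial. Let $X$ be the smooth surface $y^2z=x^3+tz^3$ in $\PP^2\times\A^1$, and give $x,y,z,t$ the weights $2,3,0,6$. The form $dx\wedge dy$ on the chart $z=1$ extends to a symplectic form of weight $5$. The affinization is the elliptic fibration given by $t$, and there are exactly two fixed points. The weight of $t$ exceeds that of the form, as Corollary \ref{cor:weights} requires.
\end{example}

\begin{example}
Theorem \ref{thm:main} does not extend to all elliptic symplectic varieties. If $\Sigma$ is a smooth projective curve of genus at least two, then $T^*\Sigma$ is elliptic. Its fundamental group has no abelian subgroup of finite index, so none of its finite \'etale covers has the stated form.
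\end{example}

\end{document}
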